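\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\fL}{\mathfrak L}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{len}
\renewcommand{\Re}{\operatorname{Re}}

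\title{A Spectral Gap for the Zeros of Cuspidal $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct cuspidal automorphic $L$-functions over $\Q$, with degree and conductor tending to infinity, which have no zeros in a fixed disc about the central point. The proof is unconditional. Adve and Giri, motivated by their spectral gap for spinors, asked whether quadratic Hecke $L$-functions can behave in this way. We show that they cannot, assuming the Riemann hypothesis for Dedekind zeta functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, and let $\Lambda(s,\pi)$ be its standard $L$-function, including the archimedean factor. \emph{Throughout, a zero means a zero of the completed $L$-function.} We call the distance from $1/2$ to the nearest zero the \emph{spectral gap} of $\pi$. This paper asks whether the gap can stay bounded below while the conductor grows.

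The Katz--Sarnak heuristics predict that the gap is typically of the order of the reciprocal of the logarithm of the analytic conductor. There is also an obstruction for individual $L$-functions. Under the Riemann hypothesis, the gap tends to zero whenever the $n$-th root of the analytic conductor tends to infinity \cite[Theorem 7]{CCM15}. So the degree has to grow. Products of a fixed finite set of $L$-functions give trivial examples, and the problem is to find cuspidal ones.

\begin{thm}[Main Theorem]\label{main}
There are a constant $c>0$ and an integer $B$ with the following property. For every sufficiently large $n$ there is a cuspidal automorphic representation $\pi_n$ of $\GL_n$ over $\Q$, unitary, spherical at infinity and of conductor $2^{n+1}3^{Bn}$, such that
\[
\Lambda(s,\pi_n)\neq0\qquad\text{for all } s\in\C \text{ with } |s-\tfrac12|\le c .
\]
\end{thm}

A typical $L$-function of this degree and conductor should have $\gg n$ zeros in this disc. Neither the Riemann hypothesis nor the Ramanujan conjecture is used.

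The height of the lowest zero of an individual $L$-function was studied by Miller \cite{Mil} and by Bober et al.\ \cite{Bob}. Results on lowest zeros in families, such as \cite{HR,CCM22}, concern the scale of the mean spacing. We know of no earlier sequence of cuspidal $L$-functions over a number field with unbounded conductor and a uniform gap.

\subsection{Relation to spinors on hyperbolic surfaces}
Adve and Giri \cite{AG} constructed a tower of spin hyperbolic surfaces with a uniform gap for the Dirac operator. Equivalently, the Selberg zeta functions twisted by the spin structures have a common zero-free disc about $1/2$. Their Question 1.2 asks whether the same can happen for $\zeta_L/\zeta_K$ along infinitely many quadratic extensions $L/K$ of number fields. The following conditional theorem answers this in the negative.

\begin{thm}\label{rigid}
Assume the Riemann hypothesis for Dedekind zeta functions, and let $\delta>0$. There are only finitely many pairs $(K,\chi)$, with $K$ a number field and $\chi$ a primitive Hecke character of $K$ of finite order, such that $L(s,\chi)$ has no zero with $|s-1/2|<\delta$.
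\end{thm}

The case $\chi=1$ is due to Tsfasman and Vl\u adu\c t \cite[Proposition 5.2]{TV}, and the proof in Appendix \ref{app} extends their positivity argument. The hypothesis corresponds to the absence of small Laplace eigenvalues, which fails for the abelian covers in \cite{AG}. Theorem \ref{main} shows that the phenomenon found there does occur in arithmetic once the rank is allowed to grow.

\subsection{Relation to moments of $L$-functions}
If Haar measure on $U(N)$ is weighted by $|\det(1-g)|^{2m}$ with $m$ proportional to $N$, the limiting eigenvalue distribution vanishes on an arc about $1$ \cite{BNR}. Accordingly, we weight a family on $\GL_n$ of conductor $e^{O(n)}$ by $|\Lambda(1/2,\pi)|^{2n-2}$. Jensen's formula reduces Theorem \ref{main} to a comparison of two shifted moments of order $2n-2$.

We evaluate these moments uniformly in $n$ (Theorem \ref{moment}). The answer has the shape predicted by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, whose resemblance to constant terms of Eisenstein series was observed in \cite{BB}. Our starting point is the relative trace formula for $\GL_n\times\GL_{n-1}$ of Yang \cite{Yan} and Jana--Nunes \cite{JN}, including the vanishing of regular orbits at large level, which goes back to \cite{MR}. In those works $n$ is fixed and the form on $\GL_{n-1}$ is cuspidal. Ours is a Borel Eisenstein series.

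The main term is a sum of $\binom{2n-2}{n-1}$ singular terms with heavy cancellation. We control it (Theorem \ref{compare}) by writing it as an integral over anticommuting matrices. Here we use the operator model of Osterwalder--Schrader \cite{OS} and a finite-dimensional form of the stochastic quantization method of Albeverio, Borasi, De Vecchi and Gubinelli \cite{ABDG}.

\subsection{Questions}
Our construction says nothing about $L$-functions of algebraic origin, or about possible zeros far from the critical line.

\begin{quest}
Is there an infinite family of irreducible Artin representations over $\Q$ with a uniform spectral gap?
\end{quest}

\begin{quest}
Can the disc in Theorem \ref{main} be replaced, unconditionally, by a strip $|\operatorname{Im}s|\le c$?
\end{quest}

\section{Setup and Preliminaries}

\subsection{Conventions}
From now on $n$ is large and $m=n-1$. Implied constants are absolute unless a subscript says otherwise. We write
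\[
X\lesssim Y\qquad\text{for}\qquad X\le e^{O(n^2)}Y .
\]
Embed $H=\GL_m$ in $\GL_n$ as the upper left block, and put $[\GL_r]=\GL_r(\Q)\bs\GL_r(\A)$. The standard column and row vectors are $e_k$ and $e_k^*$. Let $N_r\subset\GL_r$ be the upper unipotent group and $P_r$ the stabilizer of $e_r^*$, and put $N=N_m$, $P=P_m$. The standard character $\psi$ of $\Q\bs\A$ defines a character $\psi(u)=\psi(\sum u_{k,k+1})$ of $N_r(\A)$.

The Haar measure on $\GL_r(\Q_v)$ is $\delta^{-1}(t)\,du\,d^\times t\,dk$ in Iwasawa coordinates. Here $du$ is self-dual, $t$ runs over $\R_{>0}^r$ or $(p^\Z)^r$, and $dk$ has mass one. For $\PGL_n$ we set $t_n=1$. For $h\in\GL_r(\A)$, let $t_k(h)$ be the idele norm of the $k$-th diagonal Iwasawa coordinate. Right multiplication by $a\in\GL_r(\Q_v)$ changes $t_k$ by a factor of at most $\max(\|a\|,\|a^{-1}\|)$.

\subsection{Whittaker functions}
For $\alpha\in\C^r$ let $W_\alpha=\prod_vW_{\alpha,v}$ be the spherical Whittaker function. Its values on the torus do not change if signs are changed in the character of $N_r$, so we suppress these signs. At a prime, $W_{\alpha,p}(p^\lambda)$ equals $\delta^{1/2}(p^\lambda)s_\lambda(p^{-\alpha})$ for dominant $\lambda$ and is zero otherwise. At infinity $W_{\alpha,\infty}(t)=\delta^{1/2}(t)w_\alpha(t)$, where $w_\alpha$ is Givental's integral
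\begin{equation}\label{giv}
w_\alpha(t)=\int\prod_{d=1}^r(R_d/R_{d-1})^{\alpha_d/2}\,e^{-\pi U(z)}\prod_{k<l}\frac{dz_{kl}}{z_{kl}} .
\end{equation}
The integral is over positive arrays $(z_{kl})_{1\le k\le l\le r}$ with $z_{kk}=t_k^2$, and $R_d$ is the product of the entries with $l-k=r-d$. The triangle of indices has directed edges $(k,l)\to(k,l+1)$ and $(k,l)\to(k+1,l)$, and $U(z)$ is the sum of $z_{\rm tail}/z_{\rm head}$ over all edges.

For $\mu\in\R^n$ with $\sum\mu_k=0$, put
\[
G_\mu(s)=\prod_{k=1}^n\Gamma_\R(\tfrac12+s+i\mu_k),\qquad C(\mu)=\prod_{k=1}^n(1+|\mu_k|).
\]
Stade's formulas \cite{St1,St2} give, for $r\le n$ and $\Re\alpha_k>-1/2$ respectively,
\begin{gather}
\int_{t_r=1}w_0(t)^2(t_1\cdots t_r)^4\,d^\times t=2^{1-r}\,\Gamma_\R(4)^{r^2}/\Gamma_\R(4r)\lesssim1,\label{stade1}\\
\int_{N(\R)\bs H(\R)}W_{i\mu,\infty}(h)W_{\alpha,\infty}(h)\,dh=2^{-m}\prod_{k=1}^mG_\mu(\alpha_k).\label{stade2}
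\end{gather}
If $f\in C_c^\infty(\PGL_n(\R))$ is bi-$O(n)$-invariant with spherical transform $\widehat f$, the Whittaker--Plancherel theorem gives
\begin{equation}\label{planch}
\int_{N_n(\R)}f(t^{-1}ut')\psi(u)\,du=\int\widehat f(\mu)W_{i\mu,\infty}(t)W_{-i\mu,\infty}(t')\,d\nu(\mu).
\end{equation}
Here $d\nu=c_n\prod_{k\ne l}|\Gamma_\R(i\mu_k-i\mu_l)|^{-1}d\mu$ with $c_n=e^{O(n\log n)}$. See \cite{OSZ} for these facts in the coordinates of \eqref{giv}.

\subsection{Eisenstein series}\label{sec:eis}
Let $\zeta^*(s)=\Gamma_\R(s)\zeta(s)$. The completed Borel Eisenstein series on $[\GL_r]$ is the continuation of
\[
E_\alpha(h)=\prod_{k<l}\zeta^*(1+\alpha_k-\alpha_l)\sum_\gamma\big(\delta^{1/2}t_1^{\alpha_1}\cdots t_r^{\alpha_r}\big)(\gamma h).
\]
We use the following standard facts \cite{MW}. The function $E_\alpha$ is symmetric in $\alpha$, has only simple poles along $\alpha_k-\alpha_l=\pm1$, and has Whittaker function $W_\alpha$. Its constant term along a standard parabolic subgroup $R$, at $g=\diag(g_1,g_2,\dots)$, is
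\begin{equation}\label{const}
\delta_R^{1/2}(g)\sum_Sc_S(\alpha)\prod_iE_{\alpha_{S_i}}(g_i),\qquad c_S(\alpha)=\prod_{i<j}\ \prod_{k\in S_i,\,l\in S_j}\zeta^*(1+\alpha_k-\alpha_l).
\end{equation}
Here $S=(S_1,S_2,\dots)$ runs over ordered partitions of $\{1,\dots,r\}$ with the block sizes of $R$.

A \emph{wave packet} is an integral $\int_{(i\R)^r}\phi(\alpha)E_\alpha\,d\alpha$. Wave packets lie in a subrepresentation of $L^2([\GL_r])$ that is tempered at every place. By the Plancherel formula, the norm of a wave packet is $\lesssim\|\phi\prod_{k<l}\zeta^*(1+\alpha_k-\alpha_l)\|_2$. Moreover, the bilinear pairing of right translates of two wave packets involves only pairs $(\alpha,\beta)$ for which $-\beta$ is a permutation of $\alpha$.

\subsection{The prime 2}
Let $J\subset\GL_n(\Q_2)$ consist of the $g$ such that $(g-1)_{kl}$ lies in $2^{k-l}\Z_2$ for $k<l$ and in $2^{k-l+1}\Z_2$ for $k\ge l$. This is a diagonal conjugate of the Iwahori subgroup. It carries the affine generic character
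\[
\theta(g)=\psi_2\Big(\sum_{k<n}g_{k,k+1}+2^{-n-1}g_{n1}\Big)\in\{\pm1\}.
\]
Extend $\theta$ to $\Q_2^\times J$ by an unramified character. Its compact induction is a direct sum of $n$ inequivalent irreducible supercuspidal representations, each of conductor $2^{n+1}$ \cite{KL}.

Put $J_r=J\cap\GL_r(\Q_2)$ and $\kappa=\vol(N(\Q_2)\bs N(\Q_2)J_m)$. For a function $F$ on $H(\Q_2)$ or $H(\A)$, define
\[
F^\flat(h)=\frac1{\vol J_m}\int_{J_m}\theta(g)F(hg)\,dg .
\]
The number $\kappa$ is too small to be absorbed in the notation $\lesssim$, so we keep track of it.

\begin{lem}\label{two}
\begin{enumerate}
\item Let $F=F^\flat$ be a smooth function on $[H]$ with Whittaker function $W$, and suppose $h_2\in P(\Q_2)J_m$. Then $F(h)=\sum_{\gamma\in N(\Q)\bs P(\Q)}W(\gamma h)$, and $W(h)=0$ unless $h_2\in N(\Q_2)J_m$. The last assertion also holds for local Whittaker functions $W=W^\flat$.
\item $W_{\alpha,2}^\flat(1)=1$.
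\item A spherical vector $F$ in a tempered representation of $H(\Q_2)$ satisfies $\|F^\flat\|^2\lesssim\kappa\|F\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand along the columns of $N$, starting with the last. Suppose that the coefficient of frequency $\xi$ along column $r+1$ is nonzero at a point with $2$-component $g\in\GL_r(\Q_2)$. Comparison with right equivariance under the same column of $J$ gives $\xi g\in e_r^*J_r$. So $\xi\ne0$, and if $\xi=e_r^*$ then $g\in P_r(\Q_2)J_r$. Both claims follow by descending induction on $r$.

(2) Every $g\in J_m$ is a product $ug'$ in $J_m$, with $u\in N$ and $g'\in H(\Z_2)$ lower triangular. Hence $W_{\alpha,2}(g)=\theta(g)$.

(3) It suffices to treat $F=W_{\alpha,2}$ with $\alpha$ imaginary. By Bernstein's theorem \cite{Ber}, the $L^2(N\bs P)$ norm on the Whittaker model is $H$-invariant. After scaling it, we therefore have
\[
\int_{N\bs H}|W(h)|^2\phi(e_m^*h)|\det h|\,dh=\|W\|^2\int\phi .
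\]
Taking $\phi=\one_{\Z_2^m}$ gives $\|F\|\ge1$. Taking $\phi=\one_{e_m^*J_m}$ and using (1) and (2) gives $\|F^\flat\|^2=2^{m(m+1)/2}\kappa$.
\end{proof}

\section{The construction}\label{sec:constr}

We now define a weighted family, state two theorems about its moments, and deduce Theorem \ref{main}. The two theorems are proved in Sections \ref{sec:moment} and \ref{sec:compare}.

Let $q\ge9$ be a power of $3$, put $Q=2^{n+1}q$, and let $\omega$ be the Hecke character of an even primitive Dirichlet character modulo $q$. We define $f=\prod f_v$ on $\GL_n(\A)$, transforming under scalars by $\omega^{-1}$.

For $p\ge3$, let $f_p$ equal $1$ on the matrices in $\GL_n(\Z_p)$ with last row congruent to $e_n^*$ modulo $q$. Let $f_2$ equal $\theta/(\kappa\vol J_m)$ on $J$. Each of these functions vanishes off the scalar multiples of the indicated group.

At infinity, put $\eta=n^{-2}$. Let $\chi(x)=\exp(1-(1-x^2)^{-1})$ for $|x|<1$ and $\chi(x)=0$ otherwise, and set
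\[
f_0(g)=\chi\Big(\eta^{-2}\Big(|\det g|^{-2/n}\sum_{k,l}g_{kl}^2-n\Big)\Big).
\]
Let $f_\infty$ be the convolution of $f_0$ with $g\mapsto f_0(g^{-1})$ on $\PGL_n(\R)$, scaled to have integral one. Write $\len(g)$ for the Euclidean norm of the vector of logarithms of the singular values of $g$. On the support of $f_\infty$, some scalar multiple of $g$ has $\len\le2\eta$. If all $|\mu_k|\le1$, the spherical function is $1+O(n^{3/2}\eta)$ there, so $\widehat f_\infty(\mu)\ge1/2$.

Since $f_2$ is a finite sum of supercuspidal matrix coefficients, the kernel
\[
\cK(g,g')=\sum_{\gamma\in\PGL_n(\Q)}f(g^{-1}\gamma g')
\]
is cuspidal, and it decreases rapidly on $[H]\times[H]$. For cuspidal $\pi$ with central character $\omega$, the operator $\pi(f)$ is nonnegative of rank at most one. If it is nonzero, then $\pi_\infty$ is spherical and $\pi$ has conductor exactly $Q$, because $\omega$ has conductor $q$. Thus $\cK=\sum_\pi\varphi_\pi\otimes\overline{\varphi_\pi}$ for pure tensors $\varphi_\pi\in\pi$.

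The integral $\int_{[H]}\varphi_\pi E_\alpha$ unfolds to the Rankin--Selberg zeta integral (see \cite{IY}). Its local factor is a constant times $\prod_kL(\frac12+\alpha_k,\pi_v)$. This follows from \cite{St1} at infinity, from the theory of essential vectors \cite{JPSS,Mat} at odd primes, and from the proof of Lemma \ref{two}(1),(2) at $2$. Hence
\[
M(\alpha,\beta):=\iint_{[H]^2}\cK(h,h')E_\alpha(h)E_\beta(h')=\sum_\pi c_\pi\prod_{k=1}^m\Lambda(\tfrac12+\alpha_k,\pi)\Lambda(\tfrac12+\beta_k,\widetilde\pi),
\]
with weights $c_\pi\ge0$ independent of $\alpha$ and $\beta$.

Write $z=(\alpha,-\beta)\in\C^{2m}$. For an $m$-element set $I\subset\{1,\dots,2m\}$, let $\eps_I$ be the vector equal to $1$ on $I$ and $-1$ elsewhere. Put $I_0=\{1,\dots,m\}$ and $\Xi_\pi(s)=Q^{s/2}\Lambda(\frac12+s,\pi)$, and define
\begin{equation}\label{defM}
\cM(z)=Q^{\langle\eps_{I_0},z\rangle/2}M(\alpha,\beta)=\sum_\pi c_\pi\prod_{k=1}^m\Xi_\pi(\alpha_k)\,\overline{\Xi_\pi(\overline{\beta_k})}.
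\end{equation}
By the functional equation, $\overline{\Xi_\pi(-\bar s)}$ is a constant of modulus one times $\Xi_\pi(s)$. So \emph{$\cM$ is symmetric in all $2m$ variables}.

Let $\zeta^{(2)}(s)=(1-2^{-s})\zeta(s)$ and $d\sigma=2^{m(m+1)/2-2m}\widehat f_\infty\,d\nu$, a positive measure. The expected value of $\cM$ is
\begin{gather*}
\cM^*(z)=\sum_{|I|=m}Q^{\langle\eps_I,z\rangle/2}D(z_I,-z_{I^c}),\\
D(\alpha,\beta)=\prod_{k,l}\zeta^{(2)}(1+\alpha_k+\beta_l)\int\prod_{k}G_\mu(\alpha_k)G_{-\mu}(\beta_k)\,d\sigma(\mu).
\end{gather*}
The simple poles along $z_k=z_l$ cancel by symmetry, so $\cM^*$ is holomorphic for $|\Re z_k|<1/2$.

\begin{thm}\label{moment}
For every $\lambda\ge1$, and all $z$ with $|z_k|\le1/32$,
\[
|\cM(z)-\cM^*(z)|\le e^{O_\lambda(n^2)}q^{-\lambda n}.
\]
\end{thm}

Call $z$ \emph{polygonal of radius $\rho$} if its first $m$ coordinates and its last $m$ coordinates each form a regular $m$-gon inscribed in the circle $|s|=\rho$.

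\begin{thm}\label{compare}
There is an absolute constant $C_0$ such that the following holds when $q\ge e^{C_0n}$. We have $|\cM^*(0)|\ge e^{-C_0n^2}$, and for $z$ polygonal of radius $\rho\le1/32$,
\[
|\cM^*(z)|\le C_0|\cM^*(0)|+e^{C_0n^2}q^{2m}\rho^{m^2}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorems \ref{moment} and \ref{compare}]
Take $q=3^{Bn}$. If $B$ is a large absolute constant, the error in Theorem \ref{moment} with $\lambda=1$ is at most $\frac12|\cM^*(0)|$. In particular $\cM(0)>0$. Now fix $\rho>0$ so small, independently of $n$, that $e^{C_0n^2}q^{2m}\rho^{m^2}\le e^{-C_0n^2}$. Then $|\cM(z)|\le(2C_0+3)\cM(0)$ for all polygonal $z$ of radius $\rho$.

Call $\pi$ bad if $\Xi_\pi$ has a zero with $|s|\le\rho/2$. For bad $\pi$, Jensen's formula and convexity of the exponential give
\[
|\Xi_\pi(0)|^{2m}\le4^{-m}\int_0^1\prod_{k=1}^m\big|\Xi_\pi(\rho e^{2\pi i(t+k/m)})\big|^2dt .
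\]
Multiply by $c_\pi$, sum, and use \eqref{defM} with $\beta=\bar\alpha$. We obtain
\[
\sum_{\pi\text{ bad}}c_\pi|\Xi_\pi(0)|^{2m}\le4^{-m}(2C_0+3)\sum_\pi c_\pi|\Xi_\pi(0)|^{2m}.
\]
The last sum is $\cM(0)>0$. So for large $n$ some $\pi$ with $c_\pi>0$ is not bad, and the theorem holds with $c=\rho/2$.
\end{proof}

\section{Lemmas about Whittaker functions and wave packets}

The purpose of the estimates in this section is their uniformity in $n$.

\begin{lem}\label{whit}
Let $1\le k\le r\le n$, $\alpha\in(i\R)^r$ and $A\ge0$. Then
\[
\int_{t_r=1}|w_\alpha(t)|^2(t_k/t_r)^A(t_1\cdots t_r)^4\,d^\times t\lesssim e^{O(A^{3/2}n^{1/2})}.
\]
\end{lem}

\begin{proof}
Since $|w_\alpha|\le w_0$, we may take $\alpha=0$. Put $L=r-k$ and choose $\tau\in[0,1]$ uniformly at random. Consider the directed path from $(k,k)$ to $(r,r)$ whose distance from the diagonal after $s$ steps is the least integer of the same parity as $s$ that is at least $\tau\min(s,2L-s)$. Let $p_e$ be the probability that the path uses the edge $e$.

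The numbers $p_e$ belonging to step $s$ sum to one, and each is $O(1/(1+\min(s,2L-s)))$. Hence $\sum_ep_e^{3/2}=O(n^{1/2})$. Write $U(z)=\sum_ee^{x_e}$, so that $2\log(t_k/t_r)=\sum_ep_ex_e$. The inequality $yx\le e^x+y^{3/2}$, valid for $y\ge0$, gives
\[
(t_k/t_r)^{A/2}\le e^{U(z)+O(A^{3/2}n^{1/2})}.
\]
Now $\pi-1\ge\pi/2$, and the substitution $z_{ij}\mapsto2^{-i-j}z_{ij}$ doubles $U$. Thus
\[
(t_k/t_r)^{A/2}w_0(t)\le e^{O(A^{3/2}n^{1/2})}w_0(2t_1,4t_2,\dots,2^rt_r).
\]
Square this, use the invariance of $w_0$ under scalars, and apply \eqref{stade1}.
\end{proof}

\begin{lem}\label{hardy}
Let $R$ be a bounded operator between two $L^2$ spaces, and let $\mathsf w,\mathsf w'\ge0$ be functions on the underlying spaces. Suppose that, for every $t$, $R$ takes functions supported on $\{\mathsf w\le t\}$ to functions supported on $\{\mathsf w'\le t\}$. Then $\int|R\phi|^2\mathsf w'\le\|R\|^2\int|\phi|^2\mathsf w$.
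\end{lem}

\begin{proof}
We have $\one_{\mathsf w'>t}R\phi=\one_{\mathsf w'>t}R(\one_{\mathsf w>t}\phi)$. Take squared norms and integrate over $t>0$.
\end{proof}

For a column $b$ and a row $c$ of length $m$, write $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\bar u(c)=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$. The lattices $\fL=\{b:u(b)\in J\}\subset2^{-n}\Z_2^m$ and $\fL'=\{c:\bar u(c)\in J\}\subset\Z_2^m$ are stable under $J_m$.

Let $\Omega$ be the set of adelic rows or columns $x$ with $|x_\infty|\le1$ and $x_{\rm fin}\in2^{-n}\widehat\Z^m$. Let $\Omega'\subset\Omega$ be the set of rows which also satisfy $x_2\in\fL'$ and $x_3\in q\Z_3^m$. Define functions on $[H]$ by
\[
\Theta(h)=\#\{b\in\Q^m:h^{-1}b\in\Omega\},\qquad\Theta'(h)=\#\{c\in\Q^m:ch\in\Omega'\}.
\]
Counting one coordinate at a time gives, for every $\gamma\in H(\Q)$,
\begin{equation}\label{count}
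\Theta(h)\le\prod_k\big(1+2^{n+1}t_k(\gamma h)\big),\qquad\Theta'(h)\le\prod_k\big(1+2/t_k(\gamma h)\big).
\end{equation}

For $\alpha\in\C^r$ and $y\in\R^r$, where $r$ will be $m$ or $2m$, put
\[
Z(\alpha)=\prod_{k\ne l}(1-2^{\alpha_k-\alpha_l})(1-2^{\alpha_k-\alpha_l-1}),\qquad\phi_y(\alpha)=Z(\alpha)\exp\Big(n\sum_k\alpha_k^2+\langle y,\alpha\rangle\Big).
\]
The four factors of $Z$ belonging to a pair $\{k,l\}$ cancel the poles of $\zeta^*(1+\alpha_k-\alpha_l)$, and their product with it is bounded in vertical strips. For $y\in\R^m$ let $F_y=\int_{(i\R)^m}\phi_y(\alpha)E_\alpha\,d\alpha$.

\begin{lem}\label{weighted}
We have $\int_{[H]}|F_y^\flat|^2\,\Theta^2\Theta'\lesssim\kappa\,e^{2|y|_1}$.
\end{lem}

\begin{proof}
For $g\in C_c^\infty(\R^m)$ with Laplace transform $\widetilde g$, put
\[
R_0g=\int_{(i\R)^m}\widetilde g(\alpha)\prod_{k<l}\frac{1-2^{\alpha_k-\alpha_l-1}}{\zeta^*(1+\alpha_k-\alpha_l)}\,E_\alpha\,d\alpha,\qquad Rg=(R_0g)^\flat .
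\]
By Section \ref{sec:eis} and Lemma \ref{two}(3), $R$ extends to $L^2(\R^m)$ with $\|R\|^2\lesssim\kappa$.

The integrand has no poles in the closed positive chamber. So $R_0g$ is the pseudo-Eisenstein series attached to a linear combination of translates of $g$ by vectors of $\ell^1$ norm $O(n^2)$. Suppose $g$ is supported on $|x|_1\le t$ and $Rg(h)\ne0$. Then $\sum_k|\log t_k(\gamma h)|\le t+O(n^2)$ for some $\gamma$, and \eqref{count} gives $\Theta^2\Theta'(h)\lesssim e^{2t}$. By Lemma \ref{hardy},
\[
\int|Rg|^2\Theta^2\Theta'\lesssim\kappa\int|g(x)|^2e^{2|x|_1}dx .
\]
Finally, $F_y=R_0g$ for a function $g$ such that $\widetilde g$ is entire and $|\widetilde g(\alpha)|\lesssim e^{|y|_1-n|\operatorname{Im}\alpha|^2}$ for $|\Re\alpha_k|\le1$. Apply Plancherel's theorem on the $2^m$ contours $\Re\alpha_k=\pm1$.
\end{proof}

For $i+r+j=m$, let $N_{ij}\subset H$ be the unipotent radical of the standard parabolic subgroup of type $(1^i,r,1^j)$, and put $\cX_{ij}=\GL_r(\Q)N_{ij}(\A)\bs H(\A)$. Let $F^{ij}$ be the Fourier coefficient of $F$ along $N_{ij}$ for the character
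\[
\psi_{ij}(u)=\psi\Big(\sum_{k<i}u_{k,k+1}+\sum_{m-j<k<m}u_{k,k+1}\Big).
\]
By \eqref{const}, $F_y^{ij}=\sum_SF_{y,S}$, summed over partitions $S=(S_1,S_2,S_3)$ of sizes $(i,r,j)$. At $g=\diag(g_1,g_2,g_3)$,
\begin{equation}\label{piece}
F_{y,S}(g)=\delta_{(i,r,j)}^{1/2}(g)\int\phi_y(\alpha)c_S(\alpha)W_{\alpha_{S_1}}(g_1)E_{\alpha_{S_2}}(g_2)W_{\alpha_{S_3}}(g_3)\,d\alpha .
\end{equation}
Put $b_i=e_1$ and $c_j=e_m^*$ for $i,j\ge1$, and $b_0=c_0=0$. Write $y(S_1)=\sum_{k\in S_1}y_k$, and similarly for $S_3$.

\begin{lem}\label{pieces}
Suppose that $A=0$, or that $A>0$ and $m-j<k\le m$. Then
\[
\int_{\cX_{ij}}|F_{y,S}(h)|^2\,\one_\Omega(h^{-1}b_i)\one_\Omega(c_jh)\Big(\frac{t_k(h)}{t_m(h)}\Big)^Adh\lesssim e^{O(A^{3/2}n^{1/2})}e^{4y(S_3)-4y(S_1)}.
\]
\end{lem}

\begin{proof}
In \eqref{piece}, move the variables in $S_1$ to real part $-2$ and those in $S_3$ to real part $2$. No pole is crossed. Use the Plancherel bound in $g_2$, and Minkowski's inequality in the moved variables. It remains to bound, for imaginary $\alpha$,
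\[
\int_{N_j(\A)\bs\GL_j(\A)}|W_\alpha(g)|^2|\det g|^4\,\one_\Omega(e_j^*g)\,(t_{k-m+j}/t_j)^A\,dg,
\]
together with an integral over $\GL_i$ which takes the same form, with $A=0$, after an inverse transpose and reversal of coordinates. At finite places the ratio of the $t$'s is at most one on the support. These places therefore contribute at most $2^{4nj}\zeta(4)^{j^2}$. Lemma \ref{whit} bounds the real place.
\end{proof}

\section{Proof of the moment formula}\label{sec:moment}

We first derive Theorem \ref{moment} from two lemmas, whose proofs fill the rest of the section. For a function $g$ of $z=(\alpha,-\beta)$ and $x\in\R^{2m}$, write $\check g(x)=\int_{(i\R)^{2m}}\phi_x(z)g(z)\,dz$.

\begin{lem}\label{apriori}
If all $\alpha_k$ and $\beta_k$ have real part $2$, then $|M(\alpha,\beta)|\lesssim1$ and $|D(\alpha,\beta)|\lesssim1$.
\end{lem}

\begin{lem}\label{unfold}
There is a decomposition
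\[
\check\cM(x)=\sum_{|I|=m}\mathsf L_I\big(x+\tfrac12(\log Q)\eps_I\big)+X(x).
\]
The functions $\mathsf L_I$ do not depend on $q$, they satisfy $\mathsf L_I(x)=O_n(e^{-2\langle\eps_I,x\rangle})$, and $\mathsf L_{I_0}=\check D$. For every $\lambda\ge1$,
\[
|X(x)|\le q^{-\lambda n+O(n)}e^{O_\lambda(n^2)+O(|x|_1)}.
\]
\end{lem}

Since $\Gamma_\R(s+2)=s\Gamma_\R(s)/2\pi$, the bound for $D$ at $\alpha=\beta=(2,\dots,2)$ gives
\begin{equation}\label{cond}
\int C(\mu)^{2m}|G_\mu(0)|^{2m}\,d\sigma(\mu)\lesssim1 .
\end{equation}
Also, Stirling's formula gives
\begin{equation}\label{stirling}
|G_\mu(s)|\le e^{O(n(1+|s|))}C(\mu)|G_\mu(0)|\qquad(-\tfrac14\le\Re s\le2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{moment} assuming Lemmas \ref{apriori} and \ref{unfold}]
Fix $n$ and $x$ for the moment. We have $\langle\eps_{I'},\eps_{I'}-\eps_I\rangle>0$ for $I'\ne I$, so Lemma \ref{unfold} with large $\lambda$ shows that
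\[
\mathsf L_I(x)=\lim_{q\to\infty}\check\cM\big(x-\tfrac12(\log Q)\eps_I\big).
\]
As $\check\cM$ is symmetric for each $q$, every $\mathsf L_I$ is obtained from $\mathsf L_{I_0}=\check D$ by permuting the variables. Hence $X=\check g$, where $g=\cM-\cM^*$.

Next we find a second bound for $X$. By Lemma \ref{apriori} and the functional equation, $\sum c_\pi|\Xi_\pi(s)|^{2m}\lesssim q^{2m}$ on $\Re s=\pm2$. The Phragm\'en--Lindel\"of principle, applied to finite partial sums, extends this to $|\Re s|\le2$. H\"older's inequality then gives $|\cM(z)|\lesssim q^{2m}$ for $|\Re z_k|\le2$. Bounding the terms of $\cM^*$ by \eqref{cond} and \eqref{stirling}, we find
\[
|Z(z)g(z)|\lesssim q^{O(n)}e^{O(n|z|_1)}\qquad(|\Re z_k|\le\tfrac14).
\]
Shifting each contour to $\Re z_k=\pm1/4$ yields $|X(x)|\lesssim q^{O(n)}e^{-|x|_1/4}$.

Take a geometric mean of this bound and the bound in Lemma \ref{unfold}, giving the latter a small absolute weight. Since $\lambda$ there is arbitrary, we get, for every $\lambda$,
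\[
|X(x)|\le e^{O_\lambda(n^2)}q^{-\lambda n}e^{-|x|_1/8}.
\]
By Fourier inversion, $|Z(z)g(z)|\le e^{O_\lambda(n^2)}q^{-\lambda n}$ for $|z_k|\le1/16$.

It remains to divide by $Z$. On this polydisc $|Z(z)|\gtrsim\prod_{k\ne l}|z_k-z_l|$. If $|z_k|\le1/32$, the mean of $\log|Z(z+z')|$ over the torus $|z_k'|=1/32$ is therefore at least $-O(n^2)$. Since $\log|g(z)|$ is at most the mean of $\log|g(z+z')|$, the theorem follows.
\end{proof}

Both lemmas rest on the following description of the kernel. Define $\Phi=\prod\Phi_v$, a function of a column $b$, a row $c$ and $a\in H(\A)$, by
\begin{align*}
\Phi_\infty&=f_\infty(u(b)\bar u(c)a)\,\chi(cb/\eta^2),\\
\Phi_2&=\theta(u(b)\bar u(c)a)\,\one_{\fL}(b)\one_{\fL'}(c)\one_{J_m}(a)/(\kappa\vol J_m),\\
\Phi_p&=\one_{\Z_p^m}(b)\,\one_{q\Z_p^m}(c)\,\one_{H(\Z_p)}(a)\qquad(p\ge3).
\end{align*}

\begin{lem}\label{kernel}
For $h,h'\in H(\A)$,
\[
\cK(h,h')=\sum_{b,c\in\Q^m}\ \sum_{\gamma\in H(\Q)}\Phi(h^{-1}b,ch,h^{-1}\gamma h'),
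\]
and only pairs with $cb=0$ contribute. On the support of $\Phi$ we have $b,a^{-1}b\in\Omega$, $c,ca\in\Omega'$ and $\|a_\infty^{\pm1}\|\le2$. There is a function $\Phi^+$ on $H(\A)$ with $\int\Phi^+\lesssim\kappa^{-1}$ such that $\Phi$ and its $b_\infty$-derivatives of order at most $6n$ are bounded by $\Phi^+(a)$.
\end{lem}

\begin{proof}
The function $\tau(g)=g_{nn}(g^{-1})_{nn}$ is invariant under scalars and under $H\times H$. If $\gamma$ contributes to $\cK(h,h')$, the finite places give $\tau(\gamma)\in1+q\Z$, and the real place gives $|\tau(\gamma)|\le2$. So $\tau(\gamma)=1$. Scale $\gamma$ so that $\gamma_{nn}=1$. Then $\gamma=u(b)\bar u(c)a$ for unique $b,c,a$, and $\tau(\gamma)=1+cb$.

When $cb=0$ we have $\Phi(b,c,a)=f(u(b)\bar u(c)a)$. To see this at a prime, note that $\tau(g)=g_{nn}=1$ forces the scalar in the definition of $f_p$ to be a unit. Then read off $b$ from the last column of $g$, and $c$ from the last row of $g^{-1}$. Conversely, a nonzero term in the stated sum has $cb\in\Z$ and $|cb|\le\eta^2$, so $cb=0$. This proves the formula.

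The remaining claims concern the real place. Let $g=u(b)\bar u(c)a$ with $\len(g/s)\le2\eta$, $s>0$ and $|cb|\le\eta^2$. Put $v=ge_n=(b,1)^t$, so that $|v|=s(1+O(\eta))$. Then
\[
(-c,1+cb)^t=(gg^t)^{-1}v=s^{-2}\big(v+O(\eta|v|)\big).
\]
Pairing the first $m$ coordinates with $b$ shows that $x=|b|/|v|$ satisfies $x^2=O(\eta x+\eta^2)$. Hence $|b|,|c|=O(\eta)$, $s=1+O(\eta)$ and $\len(a/s)=O(\eta)$. This gives the support conditions, and confines $a$ to a union $\mathcal A$ of $O(\sqrt n)$ central translates of a ball $\{\len\le O(\eta)\}$.

The argument of $\chi$ in $f_0(u(b)g)$ is quadratic in $b$, and $|\chi^{(k)}|\le k^{O(k)}$ for $k\ge2$. So the derivatives in question are at most $n^{O(n)}\one_{\mathcal A}(a)/\int f_0$. Also $f_0(u(b)a)\ge1/2$ when $|b|,\len(a)\le\eta/10$, so $\int f_0\gtrsim\vol\{a:\len(a)\le\eta/10\}$. The last volume is $\gtrsim\vol\mathcal A$, because Haar measure has density proportional to $\prod_{k<l}\sinh|x_k-x_l|$ in Cartan coordinates.
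\end{proof}

Write $\mathcal B(F,F')=\iint\cK(h,h')F(h)F'(h')$. The kernel is $\theta$-equivariant under $J_m$ in each variable, so Lemma \ref{kernel} gives
\begin{equation}\label{geom}
\mathcal B(F,F')=\int_{[H]}\int_{H(\A)}\sum_{b,c\in\Q^m}\Phi(h^{-1}b,ch,a)F^\flat(h)F'^\flat(ha)\,da\,dh .
\end{equation}
Let $\mathcal B_0$ be the part with $c=0$.

\begin{proof}[Proof of Lemma \ref{apriori}]
Apply Poisson summation in $b$ to \eqref{geom}. The partial Fourier transform $\widehat\Phi(\xi,c,a)$ vanishes unless $\xi_2\in e_m^*J_m$. In particular the zero frequency is absent. Unfolding the other frequencies gives
\begin{equation}\label{poisson}
\mathcal B(F,F')=\int_{P(\Q)\bs H(\A)}\int_{H(\A)}\sum_c\widehat\Phi(e_m^*h,ch,a)F^\flat(h)F'^\flat(ha)|\det h|\,da\,dh,
\end{equation}
provided that this converges absolutely. Define
\[
\Upsilon(h)=|\det h|\,(1+|e_m^*h_\infty|)^{-6n}\,\one_{e_m^*J_m}(e_m^*h_2)\prod_{p\ge3}\one_{\Z_p^m}(e_m^*h_p).
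\]
By Lemma \ref{kernel} and Cauchy--Schwarz, the integral in \eqref{poisson}, with absolute values inserted, is $\lesssim\kappa^{-1}\|F^\flat\|\|F'^\flat\|$. The norms are those of $L^2(P(\Q)\bs H(\A),\Theta'\Upsilon)$.

The map $W\mapsto\sum_{\gamma\in N(\Q)\bs P(\Q)}W(\gamma\,\cdot)$ on $\psi$-equivariant functions is an isometry for the weight $\Upsilon$, by Parseval's identity along successive columns. Lemma \ref{two}(1), Lemma \ref{hardy} and \eqref{count} therefore give
\[
\|E_\alpha^\flat\|^2\le\int_{N(\A)\bs H(\A)}|W_\alpha^\flat|^2\prod_k(1+2/t_k)\,\Upsilon .
\]
On the support, each $t_k$ has component $1$ at $2$ and component at most $1$ at odd primes. So the product is at most $|\det h_{\rm fin}|^{-1}\prod_k(1+2/t_{k,\infty})$, and the resulting integral factors. The prime $2$ contributes $\kappa$. The odd primes contribute at most $\zeta(4)^{m^2}$. The real place contributes at most
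\[
\int w_0(t)^2\prod_kt_k^4(t_k+2)\cdot(1+t_m)^{-6n}\,d^\times t .
\]
This is $\lesssim1$ by Lemma \ref{whit}, because $\prod_k(t_k+2)\le(t_m+2)^m\sum_k(t_k/t_m)^m$. We have shown that both $M(\alpha,\beta)$ and the $c=0$ part of \eqref{poisson} for $(E_\alpha,E_\beta)$ are $\lesssim1$.

The same isometry turns the $c=0$ part into
\begin{equation}\label{diag}
\int_{N(\A)\bs H(\A)}\int_{H(\A)}\widehat\Phi(e_m^*h,0,a)W_\alpha^\flat(h)W_\beta^\flat(ha)|\det h|\,da\,dh ,
\end{equation}
which is an Euler product. An odd prime gives $\prod_{k,l}(1-p^{-1-\alpha_k-\beta_l})^{-1}$ by Cauchy's identity. The prime $2$ gives $\vol\fL=2^{m(m+1)/2}$ by Lemma \ref{two}. At infinity, put $h'=ha$ and combine the integral over $b$ with the $N(\R)$-part of the integral over $h'$. This produces the left side of \eqref{planch}, integrated against $W_{\alpha,\infty}\otimes W_{\beta,\infty}$. By \eqref{stade2}, the value of \eqref{diag} is $D(\alpha,\beta)$.
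\end{proof}

\begin{proof}[Proof of Lemma \ref{unfold}]
Write $x=(y,-y')$. Expanding the factors of $Z(z)$ that involve both $\alpha$ and $\beta$ gives
\[
\phi_x(z)=\sum_{v,v'}d_{v,v'}\,\phi_{y+v}(\alpha)\phi_{y'+v'}(\beta),\qquad\sum|d_{v,v'}|\lesssim1,\qquad|v|_1,|v'|_1=O(n^2).
\]
For a quantity $Y$ depending on $(y,y')$, put $Y\langle x\rangle=\sum d_{v,v'}Y(y+v,y'+v')$. With $\mathcal B=\mathcal B(F_y,F_{y'})$, we then have
\begin{equation}\label{MB}
\check\cM(x)=\mathcal B\big\langle x+\tfrac12(\log Q)\eps_{I_0}\big\rangle .
\end{equation}

\emph{Step 1: unfolding.} Put $F=F_y^\flat$ and $F'(h)=F_{y'}^\flat(ha)$. We omit $a$, and the final integration over $a$, from the notation. Fourier coefficients of $F'$ are taken for the inverse characters. All rearrangements below are justified by Cauchy--Schwarz and Lemma \ref{weighted}.

For $1\le j\le m$, put $r=m-j$ and regard $\Q^r$ as the span of $e_1,\dots,e_r$. For a row $\xi\in\Q^r$, let $F^\xi$ be the coefficient of $F$ along $N_{0j}$ for the character $\psi_{0j}(u)\psi(\sum_{k\le r}\xi_ku_{k,r+1})$. Define
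\[
\mathcal B_j=\int_{\cX_{0j}}\sum_{b,\xi\in\Q^r}F^\xi(h)F'^\xi(h)\,\Phi(h^{-1}b,e_m^*h)\,dh .
\]
In \eqref{geom}, unfold the terms with $c\ne0$ to $c=e_m^*$. Then $b\in\Q^{m-1}$, so the last column of $N$ fixes both $b$ and $c$. Parseval's identity along that column gives $\mathcal B=\mathcal B_0+\mathcal B_1$.

Let $\mathcal B_j^0$ be the part of $\mathcal B_j$ with $\xi=0$, and put $\mathcal B_0^0=\mathcal B_0$. Unfold the terms of $\mathcal B_j$ with $\xi\ne0$ to $\xi=e_r^*$. Those with $e_r^*b=0$ give $\mathcal B_{j+1}$, by Parseval's identity along column $r$. The others give
\[
X_j=\int_{P_r(\Q)N_{0j}(\A)\bs H(\A)}F^{e_r^*}(h)F'^{e_r^*}(h)\sum_{b\in\Q^r,\ e_r^*b\ne0}\Phi(h^{-1}b,e_m^*h)\,dh .
\]

In $\mathcal B_j^0$, separate $b=0$ and unfold the other terms to $b=e_1$. Then expand along the rows of the block $\GL_r$ in turn. At row $i$, separate the zero frequency and unfold the others to the character $\psi(u_{i,i+1})$. The outcome is
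\begin{equation}\label{decomp}
\mathcal B=\sum_{i+j\le m}Y_{ij}+\sum_{j=1}^{m-1}X_j,\qquad Y_{ij}=\int_{\cX_{ij}}F^{ij}(h)F'^{ij}(h)\,\Phi(h^{-1}b_i,c_jh)\,dh,
\end{equation}
where $\mathcal B_j^0=\sum_iY_{ij}$.

\emph{Step 2: the terms $Y_{ij}$.} Use \eqref{piece} to write $Y_{ij}=\sum_{S,S'}Y_{S,S'}$. By Lemmas \ref{pieces} and \ref{kernel}, and the stability of $\fL,\fL'$ under $J_m$, each term converges absolutely and
\begin{equation}\label{Ybound}
Y_{S,S'}=O_n\big(e^{2y(S_3)-2y(S_1)+2y'(S_3')-2y'(S_1')}\big).
\end{equation}

Suppose $i+j<m$, and integrate first over the middle block. By Section \ref{sec:eis}, $Y_{S,S'}\langle x\rangle$ involves $\phi_x$ only at points where $-\beta_{S_2'}$ is a permutation of $\alpha_{S_2}$. There $Z(z)=0$. Hence $Y_{ij}\langle x\rangle=0$.

Suppose $i+j=m$. The sets $I=S_1\cup(m+S_3')$ then run once through the $m$-element subsets of $\{1,\dots,2m\}$ as $j,S,S'$ vary. Multiply $h$ on the left by the element $\diag(1_i,q1_j)$ of $H(\Q_3)$. This replaces $q$ by $1$ in $\Phi_3$. The Jacobian cancels the two factors $\delta^{1/2}$ from \eqref{piece}, and the integrands are multiplied by $\prod_{k\in S_3}q^{-\alpha_k}$ and $\prod_{k\in S_3'}q^{-\beta_k}$.

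So $Y_{S,S'}\langle x\rangle$ is a function of $x+\frac12(\log q)(\eps_I-\eps_{I_0})$ which does not otherwise depend on $q$. The bound \eqref{Ybound} holds for this function as well. Since $Q/q$ depends only on $n$, \eqref{MB} produces the functions $\mathsf L_I$ with the stated bound.

For $I=I_0$ we have $j=0$, and so $\mathsf L_{I_0}(x)=\mathcal B_0\langle x\rangle$. Apply the steps that led to \eqref{diag} to $F_y$ and $F_{y'}$, writing their Whittaker functions as integrals over $\Re\alpha_k=\Re\beta_k=2$. This gives $\mathcal B_0\langle x\rangle=\int\phi_xD$ over that contour. By \eqref{cond} and \eqref{stirling} we can move back to the imaginary axes, and $\mathsf L_{I_0}=\check D$.

\emph{Step 3: the terms $X_j$.} The integrand of $X_j$ is supported on
\[
\cR=\{h:e_m^*h\in\Omega',\ t_r(h)\ge2^{-n}\};
\]
the second condition is the product formula for $e_r^*b\neq0$. Let $\Theta_r(h)=\#\{b\in\Q^r:h^{-1}b\in\Omega\}$. By Lemma \ref{kernel} and Cauchy--Schwarz,
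\begin{equation}\label{CS}
|X_j|\lesssim\kappa^{-1}\,\big\|\one_\cR(F_y^\flat)^{e_r^*}\big\|\cdot\big\|\Theta_r\one_{\Omega'}(e_m^*h)(F_{y'}^\flat)^{e_r^*}\big\| ,
\end{equation}
with norms on $P_r(\Q)N_{0j}(\A)\bs H(\A)$. Repeat the column expansions of Step 1, using $\Theta_{r-1}\le\Theta_r\le\Theta$ and discarding nonnegative terms. This bounds the square of the second norm by $\int_{[H]}|F_{y'}^\flat|^2\Theta^2\Theta'$, which is $\lesssim\kappa e^{2|y'|_1}$ by Lemma \ref{weighted}.

The set $\cR$ is left invariant under $P_r(\A)$. Expanding along the remaining columns, we see that the square of the first norm is
\[
\sum_{k=j+1}^m\int_{\cX_{0k}}\one_\cR\,\big|(F_y^{0k})^\flat\big|^2 .
\]
Now $\cR J_m$ lies in $\cR'=\{h:e_m^*h\in\Omega,\ t_r(h)/t_m(h)\ge4^{-n}q\}$. So on $\cR$ we have $F_{y,S}^\flat=(\one_{\cR'}F_{y,S})^\flat$. The function $\one_{\cR'}F_{y,S}$ is spherical, and the cutoff depends only on the block $\GL_k$. It therefore lies in the representation induced from the wave packets on $[\GL_{m-k}]$ and from $L^2(N_k(\A)\bs\GL_k(\A),\psi)$. This representation is tempered at $2$. Lemmas \ref{two}(3) and \ref{pieces} give
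\[
\|\one_\cR F_{y,S}^\flat\|^2\lesssim\kappa\|\one_{\cR'}F_{y,S}\|^2\lesssim\kappa\,(4^n/q)^Ae^{O(A^{3/2}n^{1/2})+4|y|_1}.
\]
Take $A=2\lambda n$. The powers of $\kappa$ in \eqref{CS} cancel, and
\[
|X_j|\le q^{-\lambda n}e^{O_\lambda(n^2)+2|y|_1+|y'|_1}.
\]
Together with \eqref{MB} and \eqref{decomp}, this gives the bound for $X(x)$.
\end{proof}

\section{The main term as a fermionic integral}\label{sec:compare}

Let $v_1$ and $v_2$ be holomorphic on $|s|\le1/4$ and $|s|\le1/2$ respectively. Suppose that both vanish at $0$, and that $v_1=O(m)$ and $v_2=O(1)$ on these discs. For $T>0$ consider the function
\[
\Psi(z)=\sum_{|I|=m}\ \prod_{k\in I}e^{Tz_k+v_1(z_k)}\prod_{k\in I,\ l\notin I}\frac{e^{v_2(z_k-z_l)}}{z_k-z_l},
\]
which is holomorphic near $0$.

\begin{prop}\label{psi}
Suppose that $T/m$ exceeds a sufficiently large constant. Then $|\Psi(0)|\gtrsim1$, and for $z$ polygonal of radius $\rho\le1/32$,
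\[
|\Psi(z)|\le3|\Psi(0)|+e^{2mT+O(m^2)}\rho^{m^2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{compare} assuming Proposition \ref{psi}]
For each $\mu$, put $T=\log(QC(\mu))$ and define $v_1,v_2$ by
\[
Q^s\frac{G_\mu(s)}{G_{-\mu}(-s)}=\frac{G_\mu(0)}{G_{-\mu}(0)}e^{Ts+v_1(s)},\qquad\zeta^{(2)}(1+s)=\frac{e^{v_2(s)}}{2s}.
\]
By Stirling's formula the hypotheses hold uniformly in $\mu$. If $\Psi_\mu$ is the resulting function, then
\[
\cM^*(z)=2^{-m^2}\int\Psi_\mu(z)\prod_{k=1}^{2m}\frac{Q^{-z_k/2}G_{-\mu}(-z_k)}{G_{-\mu}(0)}\,|G_\mu(0)|^{2m}\,d\sigma(\mu).
\]
For polygonal $z$, the power sums of degrees $1,\dots,m-1$ vanish. The product over $k$ is then $\exp(O(m^2(4\rho)^m))=O(1)$.

Complex conjugation of the integrand has the same effect as the substitution $z\mapsto-\bar z$, as one sees by exchanging $I$ and $I^c$ in the definition of $\cM^*$. So $\Psi_\mu(0)$ is real. It is continuous in $\mu$ and never zero, hence of constant sign. Thus
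\[
|\cM^*(0)|=2^{-m^2}\int|\Psi_\mu(0)|\,|G_\mu(0)|^{2m}d\sigma(\mu).
\]
The upper bound in Theorem \ref{compare} now follows from the proposition and \eqref{cond}.

For the lower bound, restrict to those $\mu$ with $|\mu_k-(k-\frac{n+1}2)/n|\le1/4n$ for all $k$. This set has volume $n^{-O(n)}$. On it $\widehat f_\infty\ge1/2$, $|G_\mu(0)|^{2m}\gtrsim1$, and the density of $\nu$ is $\gtrsim\prod_{k<l}((l-k)/2n)^2\gtrsim1$.
\end{proof}

We prepare the proof of Proposition \ref{psi}. Put $d=2m$, and let $\mathcal G$ be the Grassmann algebra generated by the entries of two $d\times d$ matrices $\vartheta,\bar\vartheta$. Using the Berezin integral, define
\[
\E F=\int Fe^{T\tr\vartheta\bar\vartheta}\Big/\int e^{T\tr\vartheta\bar\vartheta}\qquad(F\in\mathcal G).
\]
Call a pair $(A,\bar A)$ of $d\times d$ matrices \emph{admissible} if all their entries are anticommuting operators of square zero on a Hilbert space, and $\|A\|,\|\bar A\|\le1/8$ as block operators. The bar is only a label. The supremum of $\|F(A,\bar A)\|$ over admissible pairs is a submultiplicative seminorm $\|F\|$ on $\mathcal G$.

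For $0\le k\le d$, consider the symmetric function
\[
\sum_{i=1}^k(v_1+2mv_2)(x_i)-\sum_{i,j=1}^kv_2(x_i-x_j)=\sum_{s\ge1}a_sp_s+\sum_{s,t\ge1}a_{st}p_sp_t,
\]
where the right side is obtained by Taylor expansion, with $p_s=\sum x_i^s$ and $p_0=k$. We have $a_s=O(m4^s)$ and $a_{st}=O(4^{s+t})$. Changing $k$ by one changes $a_s$ by $O(4^s)$ and does not change $a_{st}$.

Let $\Pi_k$ be the projection onto the first $k$ coordinates. For $0\le k,l\le d$, put $\mathsf X_{kl}=\Pi_k\vartheta\Pi_l\bar\vartheta\Pi_k$. Define $V_{kl}\in\mathcal G$ by substituting $\tr\mathsf X_{kl}^s$ for $p_s$ above. Note that $\|\tr\mathsf X_{kl}^s\|\le d\,64^{-s}$.

\begin{lem}\label{gibbs}
If $T/m$ is sufficiently large, then $|\E(Fe^{V_{kl}})|\le\|F\|\,|\E e^{V_{kl}}|$ for all $F\in\mathcal G$ and all $k,l$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{psi} assuming Lemma \ref{gibbs}]
Change $k$ or $l$ by one. Then $\tr\mathsf X_{kl}^s$ changes by a sum of at most $2s$ traces, each containing a coordinate projection of rank one. By cyclicity each is, up to sign, a single matrix entry, of seminorm at most $64^{-s}$. So $V_{kl}$ changes by $O(m)$ in seminorm. Apply Lemma \ref{gibbs} in both directions, with $F$ the exponential of this change. We find that $\mathsf Z_{kl}=|\E e^{V_{kl}}|$ changes by a factor $e^{O(m)}$. Since $\mathsf Z_{00}=1$,
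\begin{equation}\label{Zratio}
\mathsf Z_{mm}=e^{O(m^2)},\qquad\mathsf Z_{m-j,m+j}\le e^{O(jm)}\mathsf Z_{mm}.
\end{equation}

For a symmetric holomorphic function $F$ of $k\le m$ variables, define
\[
\langle F\rangle_k=\frac1{k!}\oint F(x)\prod_{i\ne j}(x_i-x_j)e^{-v_2(x_i-x_j)}\prod_{i=1}^k\frac{e^{Tx_i+v_1(x_i)+2mv_2(x_i)}}{x_i^{2m}}\frac{dx_i}{2\pi i},
\]
with integration over $|x_i|=1/16$. We claim that, with $l=2m-k$,
\begin{equation}\label{bosonize}
\langle F\rangle_k=\frac{T^{kl}}{h_{kl}}\,\E\big(F(\mathsf X_{kl})e^{V_{kl}}\big),
\end{equation}
where $h_{kl}$ is the product of the hook lengths of a $k\times l$ rectangle.

By Weyl's integration formula, the contour integral of a symmetric function against $\frac1{k!}\prod_{i\ne j}(x_i-x_j)\prod x_i^{-2m}$ is its coefficient of the Schur function $s_{(l^k)}$. The Berezin integral in the $2kl$ variables occurring in $\mathsf X_{kl}$ is a multiple of the same functional. Indeed, $\int e^{\tr A\mathsf X_{kl}}=\pm(\det A)^l$ for complex $k\times k$ matrices $A$. Averaging over unitary conjugates of $A$ turns the exponential into a combination of all the $s_\lambda(A)s_\lambda(\mathsf X_{kl})$ with positive coefficients. So $\int s_\lambda(\mathsf X_{kl})\ne0$ exactly when $\lambda=(l^k)$. Finally, the coefficient of $s_{(l^k)}$ in $e^{Tp_1}$ is $T^{kl}/h_{kl}$. This proves \eqref{bosonize}.

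The residue theorem gives $\Psi(z)=\langle\prod_i(1+\epsilon(x_i))\rangle_m$, where
\[
1+\epsilon(x)=\prod_{k=1}^{2m}\frac{x}{x-z_k}\,e^{v_2(x-z_k)-v_2(x)}.
\]
In particular $|\Psi(0)|=T^{m^2}\mathsf Z_{mm}/h_{mm}$. We have $(T/2m)^{m^2}\le T^{m^2}/h_{mm}\le e^{mT}$, and so $1\lesssim|\Psi(0)|\lesssim e^{mT}$.

Let $z$ be polygonal. Its power sums of degrees $1,\dots,m-1$ vanish, so $|\epsilon(x)|\le\rho^me^{O(m)}$ on $|x|=1/16$. Expand the product $\prod(1+\epsilon(x_i))$. The terms with $j$ factors $\epsilon$ add up to $1/j!$ times an integral over $j$ variables $y_1,\dots,y_j$ on this circle. Its integrand is at most $(\rho^me^{T+O(m)})^j|\langle F_y\rangle_{m-j}|$, where now
\[
F_y(x)=\prod_{i=1}^{m-j}\prod_{s=1}^j(1-x_i/y_s)^2e^{v_2(y_s)+v_2(-y_s)-v_2(y_s-x_i)-v_2(x_i-y_s)}.
\]
We can write $F_y=\exp\sum_ig(x_i)$, with $g(0)=0$ and $g=O(j)$ on $|x|\le1/32$. Therefore $\|F_y(\mathsf X_{m-j,m+j})\|\le e^{O(jm)}$. Also
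\[
\frac{h_{mm}}{h_{m-j,m+j}}=\prod_{i=0}^{j-1}\frac{(m+i)!}{(m-j+i)!}\le(2m)^{j^2}\le T^{j^2}.
\]
By \eqref{bosonize}, Lemma \ref{gibbs} and \eqref{Zratio}, we get $|\langle F_y\rangle_{m-j}|\le e^{O(jm)}|\Psi(0)|$. Hence
\[
|\Psi(z)|\le|\Psi(0)|\sum_{j=0}^m\frac{(\rho^me^{T+O(m)})^j}{j!}\le3|\Psi(0)|\max\big(1,\rho^{m^2}e^{mT+O(m^2)}\big).
\]
The bound $|\Psi(0)|\lesssim e^{mT}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gibbs}]
We realize $\E$ by operators of small norm, and then run a Langevin dynamics that never leaves the admissible pairs.

\emph{Step 1: an operator model.} Let $\mathsf a_{ij}$ and $\mathsf b_{ij}$ be annihilation operators for $2d^2$ independent fermionic modes, and put
\[
\xi_{ij}=T^{-1/2}(\mathsf a_{ij}+\mathsf b_{ij}^*),\qquad\bar\xi_{ji}=T^{-1/2}(\mathsf a_{ij}^*-\mathsf b_{ij}).
\]
These operators anticommute and have square zero. By Wick's theorem, the vacuum expectation of $F(\xi,\bar\xi)$ is $\E F$.

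The block operator $\mathsf a=(\mathsf a_{ij})$ satisfies $\mathsf a\mathsf a^*=d-\sum_{i,i',j}e_{ii'}\otimes\mathsf a_{i'j}^*\mathsf a_{ij}$. On $\C^d\otimes\bigwedge^s(\C^d\otimes\C^d)$, the last sum is the Jucys--Murphy element $(0\,1)+\dots+(0\,s)$, acting on the row indices in $(\C^d)^{\otimes(s+1)}$. Its eigenvalues are contents of boxes in diagrams with at most $d$ rows, so they are at least $1-d$. Thus $\|\mathsf a\|\le\sqrt{2d}$. The same bound holds for the transposed matrix and for $\mathsf b$. Consequently
\[
\|\xi\|,\ \|\bar\xi\|\le2\sqrt{2d/T}.
\]
For independent copies $\xi^{(s)}$ on a common Fock space and real $c_s$, the sum $\sum c_s\xi^{(s)}$ is $(\sum c_s^2)^{1/2}$ times another such copy.

\emph{Step 2: the dynamics.} Put $V=V_{kl}$ and $\mathcal S=T\tr\vartheta\bar\vartheta+V$. Let $\partial_e$ and $\bar\partial_e$, for $e=(i,j)$, be the left derivatives in $\vartheta_{ij}$ and $\bar\vartheta_{ji}$. On $\mathcal G$ define
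\begin{align*}
LF&=T^{-1}e^{-\mathcal S}\sum_e\big(\bar\partial_e(e^{\mathcal S}\partial_eF)-\partial_e(e^{\mathcal S}\bar\partial_eF)\big)\\
&=-\mathcal NF+T^{-1}\sum_e\big(2\bar\partial_e\partial_eF+(\bar\partial_eV)\partial_eF-(\partial_eV)\bar\partial_eF\big),
\end{align*}
where $\mathcal N$ multiplies a homogeneous element by its degree. The first expression shows that $\E(e^VLF)=0$. For $0<\tau<1$, consider the substitution
\begin{equation}\label{euler}
\vartheta\mapsto(1-\tau)\vartheta+\tfrac\tau T\,\bar\partial V+\sqrt{2\tau}\,\xi,\qquad\bar\vartheta\mapsto(1-\tau)\bar\vartheta-\tfrac\tau T\,\partial V+\sqrt{2\tau}\,\bar\xi ,
\end{equation}
with the derivatives arranged as matrices. Let $R_\tau F$ be the result of making this substitution in $F$ and taking the expectation in $\xi,\bar\xi$. Then $R_\tau=1+\tau L+O(\tau^2)$ on the finite-dimensional space $\mathcal G$, where the constant may depend on $T$ and $V$.

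The constant term of $R_\tau^sF$ is the vacuum expectation of $F(A_s,\bar A_s)$. Here $(A_s,\bar A_s)$ is obtained from $(0,0)$ by $s$ steps of \eqref{euler} with independent noises. At any admissible pair, the matrices $\partial V$ and $\bar\partial V$ have norm at most
\[
\sum_{s\ge1}s\Big(|a_s|+d\sum_{t\ge1}(|a_{st}|+|a_{ts}|)64^{-t}\Big)8^{1-2s}=O(m).
\]
Suppose all earlier iterates are admissible, and solve the linear part of the recursion. Since $\tau\sum_{j\geq0}(1-\tau)^j=1$ and $2\tau\sum_{j\geq0}(1-\tau)^{2j}\le2$, Step 1 gives
\[
\|A_s\|,\ \|\bar A_s\|\le O(m/T)+4\sqrt{d/T}\le1/8 .
\]
By induction every iterate is admissible. Letting $\tau\to0$, we see that the constant term of $e^{tL}F$ is bounded by $\|F\|$ for all $t\ge0$. A limit point of the time averages of these constant terms is a linear functional $\ell$ with
\[
\ell(1)=1,\qquad\ell\circ L=0,\qquad|\ell(F)|\le\|F\| .
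\]

\emph{Step 3: uniqueness.} If $L$ has corank one, then $\E(Fe^V)=\ell(F)\,\E e^V$, which proves the lemma. In general, replace $V$ by $tV$ with $0\le t\le1$; Step 2 still applies. At $t=0$ the operator $L$ is triangular for the filtration by degree, with diagonal part $-\mathcal N$, so it has corank one. As $L1=0$ for every $t$, the corank is one for all but finitely many $t$. The inequality extends to $t=1$ by continuity.
\end{proof}

\appendix

\section{No gap for Hecke characters}\label{app}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose there are infinitely many such pairs, and let $\mathfrak f$ denote the conductor of $\chi$. Then $\ell=\log(|d_K|\,\mathrm N\mathfrak f)$ tends to infinity along a sequence of them, and $[K:\Q]=O(\ell)$ by Minkowski's bound. Let $\Lambda(s,\chi)$ include the gamma factors, the factor $(|d_K|\mathrm N\mathfrak f)^{s/2}$, and the factor $s(s-1)$ when $\chi=1$. Its zeros are zeros of the Dedekind zeta function of the class field of $\chi$. So for $s=\sigma+it$ with $\sigma>1/2$, the Hadamard factorization gives
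\begin{equation}\label{had}
\Re\frac{\Lambda'}{\Lambda}(s,\chi)=\sum_\rho\frac{\sigma-1/2}{|s-\rho|^2}\ge0 .
\end{equation}

The functions $\ell^{-1}\frac{\Lambda'}\Lambda(s,\chi)$ and $\ell^{-1}\frac{\Lambda'}\Lambda(s,1_K)$ are bounded at $s=2$. By \eqref{had} they form normal families on $\sigma>1/2$. Pass to a subsequence along which they converge to $u$ and $u_0$, and along which their Dirichlet coefficients and gamma terms converge. Put $\tau=\lim[K:\Q]/\ell$. For $\sigma>1$,
\[
u(s)=\tfrac12+g(s)-\sum_{k\ge2}b_kk^{-s},\qquad u_0(s)=c_0+g_0(s)-\sum_{k\ge2}a_kk^{-s}.
\]
Here $g$ and $g_0$ come from the gamma factors, $c_0\le1/2$, and $|b_k|\le a_k\le\tau\log k$.

By Landau's theorem on Dirichlet series with nonnegative coefficients, both formulas hold for $\sigma>1/2$. Since $u_0(\sigma)\ge0$, it follows that
\[
\Re u(\sigma+it)\ge\Re g(\sigma+it)-g_0(\sigma).
\]
For $x>0$, the function $\frac{\Gamma'}\Gamma(x)$ is increasing, and $\Re\frac{\Gamma'}\Gamma(x+iy)>\frac{\Gamma'}\Gamma(x)$ when $y\ne0$. So if $\tau>0$, then $\Re u(\sigma+i\delta/2)$ stays bounded below by a positive constant as $\sigma\downarrow1/2$. The same is true if $\tau=0$, because then $u=1/2$.

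On the other hand, every zero has ordinate at least $\delta$ in absolute value. Comparing the sums in \eqref{had} term by term gives
\[
\Re u(\sigma+i\delta/2)=O_\delta\big((\sigma-\tfrac12)\Re u(2)\big),
\]
which tends to zero as $\sigma\downarrow1/2$. This is a contradiction.
\end{proof}

\end{document}
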